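\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Heis}{Heis}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wind}{wind}
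\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\area}{area}

\title{Heisenberg homology determines pseudo-Anosov mapping classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that traces on the Heisenberg homology of ordered configuration spaces form a complete conjugacy invariant of pseudo-Anosov mapping classes of surfaces with one boundary component. For a fibered knot in $S^3$ these traces are Laurent polynomials with rational exponents. They distinguish all oriented hyperbolic fibered knots, including mutants and reverses. The proof extracts the linking numbers of periodic orbits from the traces, and then shows that these linking numbers determine the monodromy. As an application, for every prime $\ell$, two non-conjugate pseudo-Anosov classes stay non-conjugate in a finite quotient of the mapping class group in which the level-$\ell$ subgroup becomes an $\ell$-group.
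\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Alexander polynomial of a fibered knot is the characteristic polynomial of the monodromy on the first homology of the fiber. This description shows exactly what the polynomial measures and what it misses. Lawrence \cite{La} found that quantum representations of braid groups arise in the same way once the surface is replaced by its configuration spaces, and Bigelow \cite{Bi} and Krammer \cite{Kr} proved that one of her representations is faithful. In positive genus the appropriate local systems have Heisenberg monodromy. The resulting \emph{Heisenberg homology} was introduced by Blanchet, Palmer and Shaukat \cite{BPS}. De Renzi and Martel \cite{DM} found Lyubashenko's representations inside it, and Andreev \cite{And} extended their model to the projective Kerler--Lyubashenko TQFT. Coloring the points, with a parameter for each pair of colors, leads to quantum groups of higher rank \cite{BM}.

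The purpose of these models is to learn what topology quantum invariants contain. The invariants of a fibered manifold are traces of its monodromy, so the question becomes how much of a conjugacy class the traces remember. Faithfulness, even in the asymptotic form of \cite{An,FWW}, does not answer it. Colored Jones polynomials do not distinguish mutants \cite{MT}, and some torus bundles are not distinguished by any Reshetikhin--Turaev invariant \cite{Fu}. Andersen, Masbaum and Ueno \cite{AMU} asked whether quantum representations determine the Nielsen--Thurston type and the stretch factor; see \cite{De} for recent progress. We show that when all points are given different colors, Heisenberg homology determines the whole conjugacy class of a pseudo-Anosov map.

Let $\Sigma$ be a compact connected oriented surface with one boundary component, and let $F_n(\Sigma)$ be the space of ordered configurations of $n$ points. Its fundamental group has a Heisenberg quotient $\cH_n$, with one copy of $H_1(\Sigma)$ for each point and one central generator for each pair of points. The relative Borel--Moore homology
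\[
\bbH_n(\Sigma):=H_n^{BM}\bigl(F_n(\Sigma),F_n^-(\Sigma);\Z[\cH_n]\bigr)
\]
is a free $\Z[\cH_n]$-module of finite rank. Mapping classes and permutations of the points act on it semilinearly. For a prime $k$ and $n=kr$, we compose a mapping class $f$ with a product of $r$ disjoint $k$-cycles and take the trace. This gives a conjugacy invariant $Z_{k,r}(f)$, which we call a \emph{Heisenberg trace} (Definition~\ref{def:trace}). If $\det(1-f_*^k)\neq0$, as is always the case for a fibered knot in $S^3$, it is a Laurent polynomial with rational exponents in variables $t_{ij}$, $1\le i<j\le n$.

\vspace{0.5cm}
\noindent\textit{Main results.} We say that $f\in\Mod(\Sigma)$ and $f'\in\Mod(\Sigma')$ are \emph{conjugate} if an orientation-preserving diffeomorphism $\Sigma\to\Sigma'$ carries one to the other.

\begin{maintheorem}\label{thm:A}
Let $f\in\Mod(\Sigma)$ and $f'\in\Mod(\Sigma')$ be pseudo-Anosov. Suppose that there are infinitely many primes $k$ such that $Z_{k,r}(f)=Z_{k,r}(f')$ for all $r\geq1$. Then $f$ and $f'$ are conjugate.
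\end{maintheorem}

A hyperbolic fibered knot has pseudo-Anosov monodromy, and the conjugacy class of the monodromy determines the oriented knot.

\begin{corollary*}
Two oriented hyperbolic fibered knots in $S^3$ are isotopic if and only if they have the same polynomials $Z_{k,r}$.
\end{corollary*}

Theorem~\ref{thm:A} rests on a rigidity theorem in dynamics. The points of period $k$ of the pseudo-Anosov map suspend to a link in the open book with monodromy $f^k$. A \emph{$k$-matching} of $f$ with $f'$ is an equivariant bijection between their points of period $k$ which preserves all rational homology relations and all linking numbers in these links (Definition~\ref{def:matching}).

\begin{maintheorem}\label{thm:B}
If two pseudo-Anosov mapping classes admit a $k$-matching for infinitely many primes $k$, then they are conjugate.
\end{maintheorem}

No compatibility between different $k$ is assumed, and no map between the surfaces or their fundamental groups is given.

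Since $\cH_n$ is nilpotent, Heisenberg traces can be read off from a restricted class of finite quotients. Let $\Mod(\Sigma)[\ell]$ be the subgroup acting trivially on $H_1(\Sigma;\F_\ell)$.

\begin{maintheorem}\label{thm:C}
Let $\ell$ be a prime, and let $f,f'\in\Mod(\Sigma)$ be non-conjugate pseudo-Anosov classes. Then their images are non-conjugate in some finite quotient of $\Mod(\Sigma)$ in which the image of $\Mod(\Sigma)[\ell]$ is an $\ell$-group. In particular, they are non-conjugate modulo some term of the lower central series of the Torelli group.
\end{maintheorem}

\vspace{0.5cm}
The proof of Theorem~\ref{thm:A} has three steps.
\begin{enumerate}
\item A fixed point formula writes $Z_{k,r}(f)$ as a signed count of collections of periodic orbits. Such counts usually cancel heavily. We take the collection of \emph{all} orbits of period $k$ and prove that its term cannot cancel. This produces a $k$-matching.
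\item Linking with four orbits placed at the corners of a rectangle gives the indicator function of the rectangle. The symmetry of linking numbers then forces a matching to send this function to one that depends, up to a small error, on a bounded interval of time. Hence the matchings converge to a measurable conjugacy.
\item In the limit, the same symmetry says that the conjugacy respects mixed second derivatives in the flat coordinates. This makes it affine.
\end{enumerate}

Nielsen theory on configuration spaces was developed for braids by Jiang and Zheng \cite{JZ}, who also separate genuine orbits from collision terms. Park \cite{Pa} and Chauhan, Ekholm and Longhi \cite{CEL} count flow loops of fibered knots together with their linking, and relate these counts to quantum invariants. Our use of twins in the first step is borrowed from Lov\'asz's work on graph homomorphisms \cite{Lo}, and the surfaces in the second step are variants of Fried's transverse pairs of pants \cite{Fr83}. Barthelm\'e, Frankel and Mann \cite{BFM} classify transitive pseudo-Anosov flows on a \emph{given} manifold using the free homotopy classes of closed orbits; Theorem~\ref{thm:B} uses only numerical data and recovers the manifold as well. The closest result to Theorem~\ref{thm:C} that we know is due to Liu \cite{Li}. He uses twisted Lefschetz zeta functions to show that the actions on all finite quotients of the surface group determine a mapping class up to finitely many conjugacy classes. Residual $\ell$-properties, which separate elements rather than conjugacy classes, were studied by Paris \cite{Ps}.

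Section~\ref{sec:prelim} contains the background on linking and pseudo-Anosov maps. Section~\ref{sec:heis} defines the traces and proves the fixed point formula. Section~\ref{sec:orbits} constructs the matchings. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Section~\ref{sec:rigidity}, and Theorem~\ref{thm:C} in Section~\ref{sec:finite}. A lemma on Boolean functions is proved in the Appendix.

\section{Preliminaries}\label{sec:prelim}

This section fixes conventions and recalls the facts about pseudo-Anosov maps that we use.

\subsection{Notation}
\begin{itemize}
\item[-] $\Sigma$ is a compact connected oriented surface of genus $g\geq1$ with one boundary component, and $\partial_-\Sigma\subset\partial\Sigma$ is a closed arc. Mapping classes in $\Mod(\Sigma)$ fix the boundary pointwise.
\item[-] We put $H:=H_1(\Sigma;\Z)$ and write $a\cdot b$ for the intersection form.
\item[-] For a finite set $X$, we view $v\in\Q^X$ as a formal combination $\sum v_x\,x$. Functions are extended linearly: $F(v):=\sum v_xF(x)$.
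\item[-] The letter $k$ always denotes a prime. An event holds \emph{with high probability} if its probability tends to $1$ as $k\to\infty$.
\end{itemize}

\subsection{Open books and linking data}

The mapping torus of $f\in\Mod(\Sigma)$ is $\Sigma\times[0,1]/(x,0)\sim(f(x),1)$. The open book $Y(f)$ is obtained by gluing in a solid torus so that the curve $\sigma=\{p\}\times[0,1]$, $p\in\partial\Sigma$, bounds a disk.

\begin{definition}
Let $(L_i)_{i\in X}$ be an oriented link in a closed oriented $3$-manifold $Y$. Its \emph{linking datum} consists of the subspace
\[
N:=\Bigl\{v\in\Q^X\ \Big|\ \sum v_i[L_i]=0\in H_1(Y;\Q)\Bigr\}
\]
and the linking numbers $\lk(v,u)\in\Q$ for all $v,u\in N$ with disjoint supports. Two distinct indices $i,j$ are \emph{twins} if the formal difference $i-j$ lies in $N$ and $\lk(i-j,u)=0$ for all $u\in N$ with $u_i=u_j=0$.
\end{definition}

If $Y$ is a rational homology sphere, the datum is just the off-diagonal part of the linking matrix. We then write it as the monomial $\prod_{i<j}t_{ij}^{\lk(L_i,L_j)}$.

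\subsection{Pseudo-Anosov maps}

We refer to \cite{FLP} for this and the next subsection. Collapsing $\partial\Sigma$ gives a closed surface $S$ with a marked point $\infty$. The class $f$ is \emph{pseudo-Anosov} if the induced class of $(S,\infty)$ contains a pseudo-Anosov homeomorphism $\varphi$. Let $\Sing$ consist of $\infty$ and the singular points of the invariant foliations. Only $\infty$ can be $1$-pronged.

The surface $S$ has a flat cone metric of area one. Off $\Sing$ there are oriented coordinates $(\xi,\eta)$, defined up to translation and a common sign, in which $\varphi$ has derivative $\pm\operatorname{diag}(\lambda,\lambda^{-1})$ with $\lambda>1$. A \emph{rectangle} is an embedded open rectangle in $S\setminus\Sing$ with horizontal and vertical sides. Both foliations are minimal. Hence, given a rectangle, every sufficiently long horizontal or vertical segment crosses it from side to side through its middle third.

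Let $X_k$ be the set of points of least period $k$. For large $k$ it is disjoint from $\Sing$. Each $x\in X_k$ suspends to a closed curve in $Y(f^k)$ that meets every page once. We refer to the linking datum of this link as the linking datum of $X_k$. It is invariant under $\varphi$.

\begin{definition}\label{def:matching}
A \emph{$k$-matching} of $f$ with $f'$ is a bijection $\beta:X_k\to X'_k$ which satisfies $\beta\varphi=\varphi'\beta$ and identifies the two linking data.
\end{definition}

\subsection{Symbolic dynamics}\label{subs:symbolic}

For every finite invariant set $E\supset\Sing$ there is a Markov partition whose boundary contains $E$ and lies on leaves issuing from $E$. Unless stated otherwise we take $E=\Sing$. The transition graph $G$ has a vertex for each Markov rectangle $B$ and an edge for each component of $B\cap\varphi^{-1}(B')$. Its adjacency matrix is primitive. A finite path defines a \emph{cylinder}, which is a rectangle. A point lying on no leaf issuing from $E$ has a unique itinerary.

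Let $\Omega_k$ be the set of closed paths of length $k$, indexed by $\Z/k$, with the uniform probability measure. For large $k$ the non-constant paths are in bijection with $X_k$. The boundedly many constant paths will be absorbed in error terms. The Perron--Frobenius theorem gives the following two facts.
\begin{itemize}
\item[(M1)] As $k\to\infty$, the uniform measure on $X_k$ converges to area.
\item[(M2)] In $\Omega_k$, the restrictions of a path to a fixed number of arcs of $\Z/k$ at mutual distance at least $m$ are independent up to a factor $1+O(\vartheta^m)$, for some $\vartheta<1$. The same holds for subarcs of an arc $I$, conditionally on the edges outside $I$.
\end{itemize}

Let $M^E_k\subset Y(f^k)$ be the mapping torus of $\varphi^k$ on $S\setminus E$.

\begin{lemma}\label{lem:span}
There is a compact invariant set $\Lambda\subset S$, disjoint from all leaves issuing from $E$, with the following property. For large $k$, any two classes in $H_1(M^E_k;\Q)$ are represented by elements of $\Q^{\Lambda\cap X_k}$ with disjoint supports.
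\end{lemma}

\begin{proof}
Let $M^E$ be the mapping torus of $\varphi$ on $S\setminus E$. Sending a loop of $G$ to its closed orbit defines a linear map $H_1(G;\Q)\to H_1(M^E;\Q)$. By Fried's theorem \cite[Expos\'e~14]{FLP}, the cone spanned by these orbits is dual to the cone over a face of the Thurston norm ball. The latter cone contains no line, because $M^E$ is hyperbolic. So the map is onto.

Choose loops $w_1,\dots,w_s$ at one vertex that span $H_1(G;\Q)$ and whose lengths have greatest common divisor one. We may arrange that each contains a fixed non-constant path whose closed cylinder misses $E$. Let $\Lambda$ be the set coded by all bi-infinite concatenations of the $w_i$ and their shifts. No orbit in $\Lambda$ converges to $E$ in either direction, so $\Lambda$ misses the leaves issuing from $E$.

For large $k$, the non-negative integer vectors $(n_i)$ with $\sum n_i|w_i|=k$ span $\Q^s$. Hence the orbits in $\Lambda\cap X_k$ span $H_1(M^E;\Q)$. For a large prime $k$, the covering $M^E_k\to M^E$ is an isomorphism on $H_1(-;\Q)$. Choosing one point in each of these orbits therefore gives a spanning set for $H_1(M^E_k;\Q)$. Its image under $\varphi$ is a second spanning set, disjoint from the first.
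\end{proof}

\section{Heisenberg homology}\label{sec:heis}

Here we define the Heisenberg traces and express them in terms of periodic orbits.

\subsection{Heisenberg groups}

For a commutative ring $A$, let $\Heis_n(A)$ be the set of pairs $(c,h)$, where $c=(c_{ij})_{i\ne j}$ is symmetric with entries in $A$ and $h\in(H\otimes A)^n$. The product is
\begin{equation}\label{eq:product}
(c,h)(c',h')=\bigl(c_{ij}+c'_{ij}+h_i\cdot h'_j+h_j\cdot h'_i,\ h+h'\bigr).
\end{equation}
The group of \cite{BPS} has cocycle $x\cdot x'$. Formula \eqref{eq:product} arises by expanding this cocycle for $x=\sum h_i$ and giving each pair of points its own central coordinate. We will not need the diagonal terms. The symplectic group acts on $\Heis_n(A)$ through the coordinate $h$.

Fix a base configuration on $\partial_-\Sigma$. Represent a pure braid by loops $\gamma_1,\dots,\gamma_n$ in general position which meet $\partial\Sigma$ only at their endpoints. Put
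\[
h_i:=[\gamma_i],\qquad c_{ij}:=\sum_{\gamma_i(t)=\gamma_j(t')}\operatorname{sgn}(t'-t)\,\operatorname{sgn}\det\bigl(\dot\gamma_i(t),\dot\gamma_j(t')\bigr).
\]
These are homotopy invariants, because $t=t'$ never occurs at a crossing. They obey \eqref{eq:product} under concatenation. We obtain a $\Mod(\Sigma)$-equivariant homomorphism $\pi_1(F_n(\Sigma))\to\Heis_n(\Z)$. Its image is denoted by $\cH_n$.

\begin{lemma}\label{lem:formula}
The linking datum of the closure in $Y(f)$ of a pure braid depends only on its image $(c,h)\in\cH_n$ and on $f_*$. More precisely, $v\in N$ if and only if $\sum v_ih_i\in(1-f_*)(H\otimes\Q)$. If $v,u\in N$ have disjoint supports, and
\[
a:=\sum v_ih_i=(1-f_*)p,\qquad b:=\sum u_jh_j=(1-f_*)q,
\]
then, up to a universal sign,
\begin{equation}\label{eq:lk}
2\lk(v,u)=\sum_{i,j}v_iu_jc_{ij}-p\cdot b-q\cdot a.
\end{equation}
If two such pairs $((c,h),f_*)$ are conjugate in $\Heis_n(K)\rtimes\Sp_{2g}(K)$ for a field $K$ of characteristic zero, then they have the same linking datum.
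\end{lemma}

\begin{proof}
The description of $N$ follows from $H_1(Y(f))=H/(1-f_*)H$. Sliding across meridian disks of the binding turns the components into closed curves in a slab $\Sigma\times[0,1]$, projecting to the $\gamma_i$. Up to a universal sign, a crossing change has the same effect on $2\lk(v,u)$ and on $\sum v_iu_jc_{ij}$. When one cycle lies above the other, both quantities depend only on $a$ and $b$. Hence
\[
2\lk(v,u)=\sum v_iu_jc_{ij}+B(a,b)
\]
for a bilinear form $B$ that does not depend on $n$.

To compute $B$, take $n=2$. Replacing a braid $w$ by $z^{-1}wf(z)$ does not change its closure. If $w$ has image $(c;a,b)$ and $z$ has homology classes $(p,q)$, then \eqref{eq:product} shows that the new braid has image $(c-p\cdot b-q\cdot a;0,0)$. This proves \eqref{eq:lk} for integral $p,q$, and hence in general.

Finally, $(c,h)\mapsto(\sum v_iu_jc_{ij};a,b)$ is an equivariant homomorphism $\Heis_n(K)\to\Heis_2(K)$. The right side of \eqref{eq:lk} is the central element to which the image is twisted conjugate. This element is unique, since $z^{-1}f_*(z)$ is trivial whenever it is central. The last statement follows.
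\end{proof}

\subsection{Heisenberg traces}

By Lemma~\ref{lem:formula}, the kernel of $\pi_1(F_n(\Sigma))\to\cH_n$ consists of the braids whose closures in $Y(\mathrm{id})$ have null-homologous components with zero linking numbers. This condition does not involve the order of the strands. So mapping classes and permutations both lift to the $\cH_n$-cover of $F_n(\Sigma)$. A mapping class $f$ has a canonical lift $\tilde f$ fixing the base point.

Let $F^-_n(\Sigma)$ be the set of configurations with a point on $\partial_-\Sigma$. The homology $H^{BM}_*(F_n(\Sigma),F^-_n(\Sigma);\Z[\cH_n])$ is concentrated in degree $n$, where it is free of rank $n!\binom{2g+n-1}{n}$. This is the compression theorem of \cite{AP,BPS}, whose proof is independent of the local system. We denote this module by $\bbH_n(\Sigma)$. Its untwisted version was studied by Moriyama \cite{Mo}.

Let $n=kr$, and let $\tau\in S_n$ be a fixed product of $r$ disjoint $k$-cycles. Define
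\[
T:F_n(\Sigma)\to F_n(\Sigma),\qquad T(x)_{\tau(i)}=f(x_i).
\]
Choose a lift $\widetilde T$ and a basis of $\bbH_n(\Sigma)$. Write the sum of the diagonal entries of $\widetilde T$ as $\sum_{w\in\cH_n}m_ww$, and put
\[
\tr(T):=\sum_w m_w\,[w^{-1}\widetilde T].
\]
This is the usual trace of a semilinear map. It lies in the free abelian group on the $\cH_n$-conjugacy classes of lifts of $T$, and it does not depend on the choices. The $k$-th power of any lift of $T$ has the form $w\tilde f^k$ with $w\in\cH_n$. By Lemma~\ref{lem:formula}, it determines a linking datum in $Y(f^k)$, which depends only on the conjugacy class of the lift.

\begin{definition}\label{def:trace}
The \emph{Heisenberg trace} $Z_{k,r}(f)$ is the image of $\tr(T)$ in the free abelian group on linking data with index set $\{1,\dots,n\}$.
\end{definition}

If $\det(1-f_*^k)\ne0$, then $Y(f^k)$ is a rational homology sphere and $Z_{k,r}(f)$ is a Laurent polynomial with rational exponents. This holds for every prime $k$ when $\det(1-f_*)=\pm1$, because the $k$-th cyclotomic polynomial takes the value $k$ at $1$.

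\subsection{The fixed point formula}

We need a smooth representative without extra periodic points. It is obtained by the slow-down construction of Gerber and Katok \cite{GK}.

\begin{lemma}\label{lem:smooth}
Let $f$ be pseudo-Anosov and $k$ large. Then $f$ is represented by a diffeomorphism $\psi$ whose set of points of least period $k$ is $X_k$. It agrees with $\varphi$ outside small disks about $\Sing$ which miss $X_k$.
\end{lemma}

\begin{proof}
Near $\Sing$, the map $\varphi$ is the composition of a local isometry with the time-one map of $V=\log\lambda\,(\xi\partial_\xi-\eta\partial_\eta)$. Multiply $V$ by a function of the distance to $\Sing$ which vanishes to infinite order on $\Sing$, is positive elsewhere, and equals $1$ outside a very small neighborhood. The resulting map is smooth. An orbit meeting the small neighborhood stays in the local charts for $k$ steps, and there $|\xi|$ increases or $|\eta|$ decreases. So no point of period $k$ is created or destroyed.

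Blow up $\infty$ to a circle. The map acts on it by a rotation whose order is less than $k$. Attach an annulus on which all interior points move towards the outer circle, where the map is the identity. Choose the twisting in this annulus so that the result represents $f$.
\end{proof}

\begin{proposition}\label{prop:lefschetz}
Let $f$ be pseudo-Anosov and $k$ large. For every $r$,
\[
Z_{k,r}(f)=\sum_{x}\varepsilon(x)\,D(x)+(\text{a combination of linking data with twins}).
\]
The sum is over injections $x:\{1,\dots,n\}\to X_k$ with $x\circ\tau=\varphi\circ x$. Here $D(x)$ is the linking datum pulled back from $X_k$, and the sign $\varepsilon(x)=\pm1$ depends only on the image of $x$.
\end{proposition}

\begin{proof}
Use the representative $\psi$, extended to a slightly larger open surface $\Sigma^+$. Let $F_n[\Sigma^+]$ be the Axelrod--Singer compactification along the diagonals \cite{AS,Si}. It is a manifold with corners with interior $F_n(\Sigma^+)$, and diffeomorphisms and permutations act on it. A point of it has positions $x_1,\dots,x_n$, and for each pair with $x_i=x_j$ it records a ray in the tangent plane at that position.

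Let $\overline F$ be the part with all positions in $\Sigma$. Let $C\subset\overline F$ be the part where two positions coincide or some position lies on $\partial_-\Sigma$. Then $(\overline F,C)$ is a compact pair, subanalytic for a suitable analytic structure and hence triangulable. Its twisted homology is $H^{BM}_*(F_n(\Sigma),F_n^-(\Sigma);\Z[\cH_n])$. Since this is free and concentrated in degree $n$, the alternating trace on chains is $(-1)^n\tr(T)$. We apply the generalized Lefschetz theorem \cite{Hu} to $\overline F$ and to $C$ and subtract. It follows that $(-1)^n\tr(T)$ is an integer combination of classes of lifts having a fixed point, and that an isolated fixed point outside $C$ contributes its index.

A fixed point with distinct positions is an injection $x$ as in the statement, by Lemma~\ref{lem:smooth}. Its index is the product of the signs of $\det(1-d\varphi^k)$ over the orbits in its image. Its linking datum is $D(x)$.

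Now consider a fixed point with $x_i=x_j$ for some $i\neq j$. It is also fixed by $T^k=\psi^k$. To obtain its link, take a nearby configuration $y$ and join $y$ to $\psi^k(y)$ by a short path. The components $i$ and $j$ cobound a thin annulus inside a tubular neighborhood of the orbit of $x_i$. A component $l$ with $x_l\neq x_i$ misses this annulus. If $x_l=x_i$, its algebraic intersection with the annulus is the difference of the two framings of the orbit given by the rays of the pairs $(l,i)$ and $(l,j)$. Both rays are fixed by $d\psi^k$, so the two normal fields are either equal or nowhere equal. In both cases they are homotopic, and the intersection number is zero. Hence $i$ and $j$ are twins.
\end{proof}

\section{From traces to periodic orbits}\label{sec:orbits}

In this section we prove that $X_k$ has no twins, and deduce that equal traces give matchings. The tool is a cycle whose linking number with an orbit records whether the orbit passes through a given rectangle.

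\subsection{Quadruples}

\begin{definition}
Let $R,R^*$ be rectangles and $0<t<k$. A \emph{quadruple} in $(R,R^*)$ is a combination
\[
v=x_1-x_2+x_3-x_4
\]
of distinct points of $X_k\cap R$ such that $\varphi^t$ maps the segments $[x_1,x_2]$ and $[x_3,x_4]$ into $R^*$, and $\varphi^{t-k}$ maps $[x_2,x_3]$ and $[x_4,x_1]$ into $R^*$. The four segments form a closed quadrilateral $Q\subset R$. Their images form a closed quadrilateral $Q^*\subset R^*$.
\end{definition}

\begin{lemma}\label{lem:quad}
Every quadruple $v$ lies in $N$. There is a universal sign $\kappa$ such that
\[
\lk(v,u)=\kappa\sum_z u_z\bigl(\wind(Q,z)-\wind(Q^*,\varphi^tz)\bigr)
\]
for all $u\in N$ whose support contains no $z$ with $z\in Q$ or $\varphi^tz\in Q^*$. The winding numbers are zero outside $R$ and $R^*$, respectively.
\end{lemma}

\begin{proof}
Flow $[x_1,x_2]$ and $[x_3,x_4]$ forward for time $t$, and flow the other two segments backward for time $k-t$. The four resulting bands give a homology between $\pm v$ and $Q-Q^*$, where $Q$ lies in the page at time $0$ and $Q^*$ in the page at time $t$. The orbits in $u$ miss the bands. Capping off $Q$ in $R$ and $Q^*$ in $R^*$ gives a chain bounded by $\pm v$, with the stated intersection numbers.
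\end{proof}

\begin{lemma}\label{lem:exist}
Fix $\theta>0$ and a rectangle $R^*$ containing no fixed point of $\varphi$. There is a constant $C$ such that, for large $k$ and every rectangle $R$ with side lengths in $[C\lambda^{-k/2},1]$, there is a quadruple in $(R,R^*)$ with $t=\lfloor k/2\rfloor$ whose points lie, in cyclic order, at the four corners of $R$ up to a relative error $\theta$.
\end{lemma}

\begin{proof}
Shrink both rectangles slightly and take their closures. Consider the two vertical strips of relative width $\theta/2$ along the vertical sides of $R$. Their images under $\varphi^t$ are thin horizontal strips of length at least a constant times $\theta C$. For large $C$ they cross $R^*$. So the two strips contain vertical strips $c,d$ of full height which $\varphi^t$ maps onto horizontal strips of $R^*$ of full width. In the same way, near the horizontal sides of $R$ there are horizontal strips $a,b$ of full width which $\varphi^{t-k}$ maps onto vertical strips of $R^*$ of full height.

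Thus $\varphi^k$ maps a full-height substrip of $c$ affinely onto a full-width substrip of $a$. It therefore has a fixed point $x_1\in c\cap a$. Similarly we obtain $x_2\in c\cap b$, $x_3\in d\cap b$ and $x_4\in d\cap a$. These points have least period $k$, because their orbits meet $R^*$.
\end{proof}

\subsection{Absence of twins}

\begin{proposition}\label{prop:twins}
For large $k$, the linking datum of $X_k$ has no twins.
\end{proposition}

\begin{proof}
Suppose that $x,y\in X_k$ are twins for infinitely many $k$. Then so are $\varphi^jx,\varphi^jy$ for every $j$. Fix three disjoint rectangles without fixed points. One of them misses both $\varphi^tx$ and $\varphi^ty$, where $t=\lfloor k/2\rfloor$. Using it as $R^*$ in Lemmas~\ref{lem:quad} and~\ref{lem:exist}, we obtain a constant $C$ with the following property:
\begin{equation}\label{eq:test}
\text{every square rectangle centered at $x$ with side in $[C\lambda^{-k/2},1]$ contains $y$.}
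\end{equation}
Indeed, otherwise a quadruple has linking number $\pm1$ with $x-y$. The same holds for all iterates, and with $x$ and $y$ interchanged.

We claim that $\max_j\operatorname{dist}(\varphi^jx,\varphi^jy)\to0$. By \eqref{eq:test}, the only other possibility is that some iterates of $x$ and $y$ converge to two distinct points of $\Sing$. In that case follow them until one first leaves a small fixed neighborhood of $\Sing$. They are then still far apart, which contradicts \eqref{eq:test}.

Let $s_j$ be a shortest geodesic from $\varphi^jx$ to $\varphi^jy$, for $j\in\Z/k$. Call $j$ a \emph{fold} if $\varphi(s_j)\neq s_{j+1}$. There is a fold, since $\varphi^k$ preserves no non-trivial geodesic segment. Short geodesics are unique except near a $1$-pronged point. So $\infty$ is $1$-pronged, and at a fold both points are close to $\infty$.

Suppose that $0$ is a fold. Near $\infty$ the surface is $\R^2/\pm1$. Write $x=(\xi,\eta)$ and $y=(\xi',\eta')$. The two orbits stay close until they leave this chart, in both time directions. Hence $|\xi'/\xi|\to1$ and $|\eta'/\eta|\to1$. At a fold the lengths $|x-y|$ and $|x+y|$ are comparable. Therefore $y$ is approximately $\pm(\xi,-\eta)$, and $|\xi|$ and $|\eta|$ are comparable. Now \eqref{eq:test} gives $|\xi|,|\eta|=O(\lambda^{-k/2})$.

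This visit to the chart therefore lasts $k-O(1)$ steps. The same is true of any fold, so all folds occur during one visit. During it, the difference of the squared lengths of the two geodesics is $\pm4(\lambda^{2j}\xi\xi'+\lambda^{-2j}\eta\eta')$, which changes sign only once. So there is exactly one fold.

The bands swept out by the $s_j$ thus give a homology between $x-y$ and a small loop around $\infty$. They lie within $o(1)$ of a fixed compact part of the leaves issuing from $\infty$, so they miss the set $\Lambda$ of Lemma~\ref{lem:span}. Choose $u\in\Q^{\Lambda\cap X_k}$ in the class of $\sigma$. Then $u\in N$, and $u$ has intersection number $\pm1$ with a page. The small loop around $\infty$ bounds a page, so $\lk(x-y,u)=\pm1$. This is a contradiction.
\end{proof}

\subsection{Construction of matchings}

\begin{proposition}\label{prop:matching}
Let $f,f'$ be pseudo-Anosov and $k$ large. If $Z_{k,r}(f)=Z_{k,r}(f')$ for all $r$, then there is a $k$-matching of $f$ with $f'$.
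\end{proposition}

\begin{proof}
We may assume $|X_k|\geq|X'_k|$. Take $n=|X_k|$. Every injection $x$ in Proposition~\ref{prop:lefschetz} is then a bijection onto $X_k$, so all the signs $\varepsilon(x)$ are equal. By Proposition~\ref{prop:twins}, the datum $D(x)$ has no twins. Its coefficient in $Z_{k,r}(f)$ is therefore non-zero.

Hence $D(x)$ also occurs in $Z_{k,r}(f')$. Having no twins, it equals $D(x')$ for an equivariant injection $x'$ into $X'_k$. This injection is a bijection, and $x'\circ x^{-1}$ is a matching.
\end{proof}

\section{Linking numbers determine the monodromy}\label{sec:rigidity}

We now prove Theorem~\ref{thm:B}. Let $\beta_k:X_k\to X'_k$ be matchings, defined for an infinite set of primes $k$. We pass to subsequences freely. Fix Markov partitions for $\varphi$ and $\varphi'$.

\subsection{Random quadruples}

The \emph{$m$-gap} of a closed path at time $j$ is its subpath from time $j-m$ to time $j+m$. For $m=0$ it is a vertex. Fix the positions of two disjoint gaps, at times $j$ and $j'$. Draw a path $\omega_1\in\Omega_k$ uniformly. Then redraw each of the two complementary arcs, uniformly and independently, keeping the gaps. Let $\omega_3$ be the path with both arcs new, and let $\omega_2,\omega_4$ be the two mixed paths. Each $\omega_i$ is uniformly distributed. We call
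\[
u=\omega_1-\omega_2+\omega_3-\omega_4
\]
a \emph{random quadruple}. With high probability, either $u=0$, or $\varphi^ju$ is a quadruple in the cylinders of the two gaps.

We say that functions $F_k$ on $\Omega_k$ are \emph{local at $j_k$} if
\[
\lim_{M\to\infty}\limsup_k\bigl\|F_k-\bbE[F_k\mid\text{the $M$-gap at }j_k]\bigr\|_2=0.
\]
The following lemma is proved in the Appendix.

\begin{lemma}\label{lem:local}
Let $F_k:\Omega_k\to\{0,1\}$ have means converging to a number in $(0,1)$. Suppose that there are $\epsilon_m\to0$ such that
\[
\bbP\bigl(F_k(u)\neq0\bigr)\le\epsilon_m+o(1)
\]
for each fixed $m$, uniformly over random quadruples $u$ defined by two $m$-gaps. Then, along a subsequence, $F_k$ is local at some $j_k$.
\end{lemma}

\subsection{A measurable conjugacy}

\begin{proposition}\label{prop:measurable}
After composing the $\beta_k$ with powers of $\varphi'$ and passing to a subsequence, the distribution of $(x,\beta_kx)$ for uniform $x\in X_k$ converges to the distribution of $(x,\Theta x)$ for uniform $x\in S$. Here $\Theta:S\to S'$ is an area-preserving measurable isomorphism with $\Theta\varphi=\varphi'\Theta$.
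\end{proposition}

\begin{proof}
Let $R\subset S$ be a small rectangle, and put $F^R_k:=\one_R\circ\beta_k^{-1}$. We check the hypothesis of Lemma~\ref{lem:local} for this function on $\Omega'_k$. By Lemma~\ref{lem:exist} there are quadruples $v_k$ whose points converge to the corners of $R$, and whose quadrilaterals $Q^*$ shrink to a point. Let $u$ be a random quadruple in $\Omega'_k$ defined by two $m$-gaps. Each of the four points of $\beta_k^{-1}u$ is uniformly distributed. By Lemma~\ref{lem:quad} and (M1), with high probability
\[
\pm F^R_k(u)=\lk(v_k,\beta_k^{-1}u)=\lk(\beta_kv_k,u).
\]
Now apply Lemma~\ref{lem:quad} to $u$. The right side vanishes unless one of the two random gaps agrees with the corresponding gap of one of the four points of $\beta_kv_k$. The probability of this tends to zero with $m$, uniformly in the positions of the gaps. So $F_k^R$ is local at some $j_k(R)$.

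Fix a small rectangle $R_0$. Composing $\beta_k$ with a power of $\varphi'$, we arrange that $j_k(R_0)=0$. Choose a countable family of small rectangles, each contained in $R_0$ or disjoint from it, which generates the Borel sets modulo null sets. A diagonal subsequence makes all the $F_k^R$ local. If $j_k(R)$ were unbounded modulo $k$, then by (M2) the functions $F^R_k$ and $F^{R_0}_k$ would be asymptotically independent along a subsequence. This would give $\area(R\cap R_0)=\area(R)\area(R_0)$, which is false. Hence all the $F^R_k$ are local at $0$.

Let $\nu$ be a weak limit on $S\times S'$ of the distributions of $(x,\beta_kx)$. It is invariant under $\varphi\times\varphi'$, and its marginals are the area measures. Cylinders have null boundary, so locality shows that each $\one_R(x)$ is $\nu$-almost surely a function of the second coordinate $x'$. Thus $x$ is a function of $x'$.

Apply the same argument to $\beta_k^{-1}$. It gives times $j'_k$ such that the functions $\one_U\circ\beta_k$ are all local at $j'_k$, for a generating family of rectangles $U\subset S'$. If $j'_k$ were unbounded, then $\nu$ would be a product measure by (M2). This is impossible, as $x$ is a function of $x'$. So $j'_k$ is bounded, and $x'$ is also a function of $x$.
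\end{proof}

\subsection{The corner identity}

For a rectangle $R$, let $\square R$ be the sum of its upper right and lower left corners, minus the sum of the other two corners. This does not depend on the oriented chart. For a function $F$, the number $F(\square R)$ is its mixed second difference. Two rectangles in general position in one chart satisfy
\begin{equation}\label{eq:symmetry}
\one_R(\square U)=\one_U(\square R).
\end{equation}

\begin{lemma}\label{lem:corner}
Let $v_k$ be quadruples whose points converge to the corners of a rectangle $R$, with signs chosen so that $v_k\to\square R$. Suppose that $Q\to\partial R$, that the diameter of $Q^*$ tends to zero, and that the four points of $\beta_kv_k$ converge, with signed sum $\mu$. Then
\[
\one_{\Theta R}(\square U)=\one_U(\mu)
\]
for almost every rectangle $U$ contained in a Markov rectangle of $S'$.
\end{lemma}

\begin{proof}
Let $u_k$ be the random quadruple in $\Omega'_k$ defined by the $0$-gap at time $0$ and the $\lfloor k/4\rfloor$-gap at time $\lfloor k/2\rfloor$. Its points converge in distribution to the corners of a random rectangle $U$ inside a Markov rectangle, whose four sides are placed uniformly and independently. Its second quadrilateral lies in a random cylinder which, with high probability, misses the four relevant iterates of the points of $\beta_kv_k$. Choose the sign of $u_k$ so that it converges to $\square U$. By Lemma~\ref{lem:quad}, the equality $\lk(v_k,\beta_k^{-1}u_k)=\lk(\beta_kv_k,u_k)$ reads
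\[
\one_R(\beta_k^{-1}u_k)=\one_{U}(\beta_kv_k)
\]
with high probability. Each point of $u_k$ is uniformly distributed. So, by Proposition~\ref{prop:measurable}, the pair $(u_k,\beta_k^{-1}u_k)$ converges in distribution to $(\square U,\Theta^{-1}\square U)$. Almost surely no limit point lies on the boundary of the rectangle against which it is tested, and we may pass to the limit.
\end{proof}

We apply the lemma to the same kind of random quadruples $v_k$ in $\Omega_k$. The pair $(v_k,\beta_kv_k)$ converges in distribution to $(\square R,\Theta\square R)$. By Skorokhod's representation theorem we may take the convergence to be almost sure. Hence
\begin{equation}\label{eq:corner}
\boxed{\one_R(\Theta^{-1}\square U)=\one_U(\Theta\square R)}
\end{equation}
for almost all rectangles $R\subset S$ and $U\subset S'$ contained in Markov rectangles.

For almost every $R$, the combination $\Theta\square R$ consists of four distinct points, each inside a Markov rectangle. Identity \eqref{eq:corner} says that on every Markov rectangle $B'$ of $S'$, almost everywhere,
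\begin{equation}\label{eq:wave}
\one_{\Theta R}(\xi,\eta)=a(\xi)+b(\eta)+\sum_i\pm\one_{\{\xi>\xi_i,\ \eta>\eta_i\}}.
\end{equation}
Here $a$ and $b$ are bounded measurable functions, and the sum runs over the points $(\xi_i,\eta_i)$ of $\Theta\square R$ in $B'$, with their signs. The same holds for $\Theta^{-1}$.

\subsection{Regularity}

\begin{proposition}\label{prop:homeo}
The map $\Theta$ agrees almost everywhere with an orientation-preserving homeomorphism.
\end{proposition}

\begin{proof}
Sets are taken modulo null sets.

\emph{Step 1: an open set with small image.} Choose a generic rectangle $U_0$ whose closure lies in a Markov rectangle $B'$. Near one of the four points of $\Theta^{-1}\square U_0$, taken as the origin, \eqref{eq:wave} gives
\[
\one_{\Theta^{-1}U_0}=a(\xi)+b(\eta)\pm\one_{\{\xi>0,\ \eta>0\}}.
\]
Take the essential infimum over each of the four small quadrants, and form the alternating sum of the four results. The contributions of $a$ and $b$ cancel, so the sum is $\pm1$. Hence one of the infima is $1$. Thus $\Theta^{-1}U_0$ contains a rectangle $O$, which lies in a Markov rectangle.

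\emph{Step 2: $\Theta$ is affine on $O$.} For almost every $R\subset O$, the set $\Theta R$ and the four points of $\Theta\square R$ lie in $U_0$. So \eqref{eq:wave} vanishes near $\partial B'$. Vanishing near the left and lower sides gives $a+b=0$. Vanishing near the other two sides shows that the signs of the points add up to zero on each horizontal and each vertical line. The four points are therefore the corners of a rectangle, and $\Theta R$ is that rectangle. By continuity in $L^1$, the image of every rectangle $R\subset O$ is a rectangle.

Rescale $O$ and $\Theta O$ to unit squares. The image of $\{\xi<s\}$ is a rectangle of area $s$ whose complement is a rectangle. So it is the strip of width $s$ along one side. These strips are nested, so the side does not depend on $s$. Thus one coordinate of $\Theta$ is $\xi$ or $1-\xi$. In the same way the other is $\eta$ or $1-\eta$.

\emph{Step 3: $\Theta$ is Lipschitz.} Almost every backward orbit visits the middle of $O$ infinitely often. Hence every segment of almost every horizontal leaf is the image of a segment in $O$ under $\varphi^j$, for arbitrarily large $j$. On it we have $\Theta=\varphi'^{\,j}\circ\Theta|_O\circ\varphi^{-j}$ almost everywhere. The two stretch factors are equal, since $|X_k|=|X'_k|$ for infinitely many $k$. If $\Theta|_O$ interchanged horizontal and vertical directions, this formula would make $\Theta$ constant on almost every horizontal leaf, which is impossible. So $\Theta|_O$ preserves the two directions, and $\Theta$ multiplies length by a fixed constant along almost every horizontal leaf. The same holds for vertical leaves.

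By Fubini's theorem, $\Theta$ is almost everywhere equal to a Lipschitz map on each rectangle, with a uniform constant. So it has a Lipschitz representative on $S$. The same applies to $\Theta^{-1}$, which is affine on $\Theta O$. Hence $\Theta$ is a homeomorphism.

\emph{Step 4: orientation.} Take generic rectangles $R,R_1\subset O$, each containing exactly one corner of the other, and put $U=\Theta R_1$. If $\Theta$ reversed orientation, then $\Theta^{-1}\square U=-\square R_1$. Identity \eqref{eq:corner} would give $-\one_R(\square R_1)=\one_{R_1}(\square R)\neq0$, contradicting \eqref{eq:symmetry}.
\end{proof}

\subsection{The binding}

We identify $(S',\varphi')$ with $(S,\varphi)$ by $\Theta$. This preserves the foliations, the area and the orientation. It remains to compare the marked points $\infty,\infty'$ and the twisting along the boundary. Let $\Lambda$ be given by Lemma~\ref{lem:span} for $E=\Sing\cup\{\infty'\}$.

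\begin{lemma}\label{lem:exact}
For large $k$, the matching $\beta_k$ is the identity on $\Lambda\cap X_k$.
\end{lemma}

\begin{proof}
The set $\Lambda$ is invariant and lies at positive distance from the boundary of the Markov partition of $S'$. So it suffices to show that $\operatorname{dist}(x,\beta_kx)\to0$ uniformly on $\Lambda\cap X_k$, for then $x$ and $\beta_kx$ have the same itinerary.

Suppose that $x_k\to x\in\Lambda$ and $\beta_kx_k\to y\neq x$. For a large fixed $M$, replace the itinerary of $x_k$ on $[M,2M]$ by a different path with the same endpoints, and do the same on $[-2M,-M]$. Making neither, one or both of these changes gives a quadruple $v_k$ containing $x_k$. Its quadrilateral $Q^*$ at time $\lfloor k/2\rfloor$ shrinks to a point. Along a subsequence, $\pm v_k\to\square R$ for a small rectangle $R$ with $x$ as a corner. The rectangle is non-degenerate because $x$ has a unique itinerary. For large $M$, its closure misses $y$ and lies inside a Markov rectangle.

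By Lemma~\ref{lem:corner} and \eqref{eq:symmetry}, the limit $\mu$ of $\pm\beta_kv_k$ agrees with $\square R$ on this Markov rectangle. Since $\mu$ has only four points, all of them are corners of $R$. One of them is $y$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Fix a large $k$. Both $Y=Y(f^k)$ and $Y'=Y(f'^k)$ contain $M^E_k$. By Lemma~\ref{lem:exact}, the set $\Lambda\cap X_k$ has the same linking datum in $Y$ and in $Y'$. Let $\sigma\subset M^E_k$ be the curve near $\infty$ which bounds a meridian disk of the binding of $Y$.

Suppose that $\infty\neq\infty'$. Let $\delta$ be a small loop around $\infty'$ in a page. By Lemma~\ref{lem:span}, choose $v,u\in\Q^{\Lambda\cap X_k}$ with disjoint supports, homologous in $M^E_k$ to $\delta$ and $\sigma$. Both are null-homologous in $Y$, hence in $Y'$. Let $C$ be a rational chain in $M^E_k$ with boundary $v-\delta$. In $Y$ the loop $\delta$ bounds a small disk missing $u$, so $\lk(v,u)=C\cdot u$. In $Y'$ it bounds a page, so $\lk(v,u)=C\cdot u\pm1$. This contradiction shows that $\infty=\infty'$.

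Consequently, after conjugation, $f'$ is the product of $f$ with the $e$-th power of the boundary twist for some $e\in\Z$. Choose $v,u$ with disjoint supports, both homologous to $\sigma$, and a chain $C$ with boundary $v-\sigma$. In $Y$ we have $\lk(v,u)=C\cdot u$. In $Y'$ the curve bounding a meridian disk is $\sigma\pm ke\,\delta$, so $\lk(v,u)=C\cdot u\pm ke$. Hence $e=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Combine Proposition~\ref{prop:matching} with Theorem~\ref{thm:B}.
\end{proof}

\section{Conjugacy in finite quotients}\label{sec:finite}

We reduce Heisenberg homology modulo powers of a prime $\ell$. Let $\cH_{n,a}$ be the quotient of $\cH_n$ by the subgroup generated by all $\ell^a$-th powers. It is a finite $\ell$-group. Put
\[
A_a:=(\Z/\ell^a)[\cH_{n,a}],\qquad V_a:=A_a\otimes_{\Z[\cH_n]}\bbH_n(\Sigma).
\]
Let $\Gamma_a$ be the finite group through which $\Mod(\Sigma)$ acts on the pair $(\cH_{n,a},V_a)$ by canonical lifts.

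\begin{lemma}\label{lem:lgroup}
The image of $\Mod(\Sigma)[\ell]$ in $\Gamma_a$ is an $\ell$-group.
\end{lemma}

\begin{proof}
The group $\Mod(\Sigma)[\ell]$ acts trivially on the center of $\cH_n$ and on $H/\ell H$. So it acts unipotently on the Frattini quotient of $\cH_{n,a}$, and hence through an $\ell$-group on $\cH_{n,a}$.

Let $J$ be the radical of $A_a$, so that $A_a/J=\F_\ell$. Since $V_a$ is free, its $J$-adic filtration has quotients $J^i/J^{i+1}\otimes V_a/JV_a$. It remains to show that the action on
\[
V_a/JV_a=H^{BM}_n(F_n(\Sigma_0);\F_\ell),\qquad \Sigma_0:=\Sigma\setminus\partial_-\Sigma,
\]
is unipotent. The action on $H^{BM}_*(\Sigma_0^n;\F_\ell)=(H/\ell H)^{\otimes n}$ is trivial. The complement of $F_n(\Sigma_0)$ in $\Sigma_0^n$ is stratified by copies of $F_j(\Sigma_0)$ with $j<n$. The claim follows by induction from the long exact sequences of this stratification.
\end{proof}

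\begin{proof}[Proof of Theorem~\ref{thm:C}]
Suppose that $f$ and $f'$ are conjugate in $\Gamma_a$ for all $n$ and $a$. By Lemma~\ref{lem:lgroup} and Theorem~\ref{thm:A}, it suffices to prove that $Z_{k,r}(f)=Z_{k,r}(f')$.

Choose a lift of $\tau$ using a braid in a collar of $\partial\Sigma$. It commutes with all canonical lifts of mapping classes. Write $\tr(T)$ and $\tr(T')$ as finite combinations of lifts. Replace each lift by its $k$-th power, viewed in $\cH_{n,a}\rtimes\Gamma_a$. The traces can be computed modulo $\ell^a$ on $V_a$, where $f$ and $f'$ are conjugate. Hence each conjugacy class of $\cH_{n,a}\rtimes\Gamma_a$ has the same total coefficient modulo $\ell^a$ in the two combinations.

By \eqref{eq:product}, the group $\Heis_n(\Z/\ell^a)$ has exponent $\ell^a$. So $\cH_{n,a}\rtimes\Gamma_a$ maps to $\Heis_n(\Z/\ell^a)\rtimes\Sp_{2g}(\Z/\ell^a)$. Only finitely many elements occur in the two combinations. By compactness, if $a$ is large, then any two of them that are conjugate modulo $\ell^a$ are conjugate over the $\ell$-adic integers. They then have the same linking datum, by Lemma~\ref{lem:formula}. Therefore $Z_{k,r}(f)\equiv Z_{k,r}(f')\pmod{\ell^a}$ for all large $a$, and the two traces are equal.

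The last statement of the theorem follows because the image of the Torelli group in $\Gamma_a$ is nilpotent.
\end{proof}

\section{Discussion}

We close with the limits of these results and some questions they suggest.
\begin{enumerate}
\item Theorem~\ref{thm:A} uses configuration spaces with arbitrarily many points. It does not show that a single module $\bbH_n(\Sigma)$ is faithful, and it does not decide the linearity of mapping class groups.
\item The proof needs independent parameters for different pairs of points. The TQFT of \cite{And} has a single parameter, and we do not know how much of the periodic orbit structure it retains. The permutation $\tau$ is also used in an essential way: it records the direction of time, and so separates a knot from its reverse.
\item We have treated only pseudo-Anosov classes on surfaces with one boundary component. Reducible classes and closed surfaces remain to be done. The boundary plays no role in Propositions~\ref{prop:measurable} and~\ref{prop:homeo}, which suggests that the closed case is within reach.
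\item We do not know whether the polynomials $Z_{k,r}$ of a fibered knot are determined by its Vassiliev invariants. If they are, then Vassiliev invariants distinguish oriented hyperbolic fibered knots.
\end{enumerate}

\section{Appendix}

We prove Lemma~\ref{lem:local}. It is in the spirit of the theorem of Friedgut, Kalai and Naor \cite{FKN} that an almost additive Boolean function is close to a function of one coordinate.

Write $F=F_k$. For an arc $I$ of edges, let $\bbE_I$ be the conditional expectation given the edges outside $I$, and put
\[
d(I):=\|F-\bbE_IF\|_2.
\]
This is increasing in $I$. On the whole cycle it is the standard deviation of $F$, which converges to some $d_0>0$.

\begin{lemma}\label{lem:sub}
There is $m_0$ such that
\[
d(I\cup J)\le2\bigl(d(I)+d(J)\bigr)
\]
whenever the arcs $I$ and $J$ overlap in at least $m_0$ edges at each end where they meet.
\end{lemma}

\begin{proof}
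Put $P=F-\bbE_{I\cup J}F$. By (M2), conditionally on the edges outside $I\cup J$, the restrictions to $I\setminus J$ and $J\setminus I$ are almost independent. Hence $\|\bbE_I\bbE_JP\|_2\le\frac12\|P\|_2$ if $m_0$ is large. On the other hand,
\[
\|P-\bbE_I\bbE_JP\|_2\le\|P-\bbE_IP\|_2+\|P-\bbE_JP\|_2=d(I)+d(J).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:far}
Under the hypotheses of Lemma~\ref{lem:local}, let $I=I_k$ and $J=J_k$ be arcs whose distance in $\Z/k$ tends to infinity. Then $d(I)\,d(J)\to0$.
\end{lemma}

\begin{proof}
Fix $m$. Place an $m$-gap in each of the two intervals separating $I$ from $J$, and let $W$ be the pair of random gaps. Given $W$, the complementary arcs $I^+\supset I$ and $J^+\supset J$ are independent. Let $p(W)$ and $q(W)$ be the conditional probabilities that $F$ changes when $I^+$, respectively $J^+$, is redrawn.

Given $W$, draw three independent paths $a_1,a_2,a_3$ on $I^+$ and $b_1,b_2,b_3$ on $J^+$. With probability $p(W)q(W)$ we have both
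\[
F(a_1,b_3)\neq F(a_2,b_3)\qquad\text{and}\qquad F(a_3,b_1)\neq F(a_3,b_2).
\]
In that case one of the nine mixed differences in this $3\times3$ array is non-zero. Otherwise $F$ would be, on the array, the sum of a non-constant function of $a$ and a non-constant function of $b$, and would take at least three values. Therefore
\[
\bbE[p(W)q(W)]\le9\epsilon_m+o(1).
\]
Let $\Psi_I:=\bbE_I\bigl[(F-\bbE_IF)^2\bigr]$, and define $\Psi_J$ in the same way. Then $\bbE\Psi_I=d(I)^2$ and $p(W)\geq2\,\bbE[\Psi_I\mid W]$, and similarly for $J$.

Now fix $L$, and consider $L$ positions $W_1,\dots,W_L$ of the pair of gaps whose mutual distances tend to infinity. They are asymptotically independent by (M2). Bessel's inequality gives
\[
\sum_i\Var\bbE[\Psi_I\mid W_i]\le1+o(1),
\]
and the same for $\Psi_J$. For some $i$, both variances are thus at most $3/L$. Using this position, we obtain
\[
4\bigl(d(I)^2d(J)^2-3/L\bigr)\le9\epsilon_m+o(1).
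\]
Let $k\to\infty$, and then $L,m\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Suppose first that, along a subsequence, there are arcs $I_k$ of bounded length with $d(I_k)$ bounded away from zero. Choose a time $j_k$ in $I_k$. If $F_k$ were not local at $j_k$, then along a further subsequence there would be $M_k\to\infty$ such that the complement $J_k$ of the $M_k$-gap at $j_k$ has $d(J_k)$ bounded away from zero. This contradicts Lemma~\ref{lem:far}.

Otherwise there are $L_k\to\infty$, with $L_k=o(k)$, such that $d=o(1)$ on all arcs of length at most $3L_k$. By Lemma~\ref{lem:sub}, extending an arc at one end by at most $2L_k$ edges at most doubles $d$, up to $o(1)$. Grow an arc one edge at a time, and let $I$ be the first arc with $d(I)\geq d_0/100$. Then $d(I)\le2d_0/100+o(1)$.

Let $I'$ be obtained by extending $I$ by $L_k+m_0$ edges at both ends. Then $d(I')\le8d_0/100+o(1)$, so $I'$ is a proper arc. Let $J$ be the complement of the $L_k$-neighborhood of $I$. Lemma~\ref{lem:sub}, applied to $I'$ and $J$, gives
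\[
d(J)\geq d_0/2-8d_0/100-o(1).
\]
This again contradicts Lemma~\ref{lem:far}, so the second case does not occur.
\end{proof}

\begin{thebibliography}{FWW}

\bibitem[An]{An} J.~E. Andersen, Asymptotic faithfulness of the quantum $SU(n)$ representations of the mapping class groups, \emph{Ann. of Math.} 163 (2006).

\bibitem[AMU]{AMU} J.~E. Andersen, G. Masbaum and K. Ueno, Topological quantum field theory and the Nielsen--Thurston classification of $M(0,4)$, \emph{Math. Proc. Cambridge Philos. Soc.} 141 (2006).

\bibitem[And]{And} A. Andreev, Homological topological quantum field theories, arXiv:2607.09601.

\bibitem[AP]{AP} C. Anghel and M. Palmer, Lawrence--Bigelow representations, bases and duality, arXiv:2011.02388.

\bibitem[AS]{AS} S. Axelrod and I.~M. Singer, Chern--Simons perturbation theory II, \emph{J. Differential Geom.} 39 (1994).

\bibitem[BFM]{BFM} T. Barthelm\'e, S. Frankel and K. Mann, Orbit equivalences of pseudo-Anosov flows on $3$-manifolds, \emph{Invent. Math.} (2025).

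\bibitem[Bi]{Bi} S. Bigelow, Braid groups are linear, \emph{J. Amer. Math. Soc.} 14 (2001).

\bibitem[BM]{BM} S. Bigelow and J. Martel, Quantum groups from homologies of configuration spaces, arXiv:2405.06982.

\bibitem[BPS]{BPS} C. Blanchet, M. Palmer and A. Shaukat, Heisenberg homology on surface configurations, arXiv:2109.00515.

\bibitem[CEL]{CEL} S. Chauhan, T. Ekholm and P. Longhi, Open strings on knot complements, arXiv:2601.22922.

\bibitem[DM]{DM} M. De Renzi and J. Martel, Homological construction of quantum representations of mapping class groups, arXiv:2212.10940.

\bibitem[De]{De} R. Detcherry, The Andersen--Masbaum--Ueno conjecture for the derived subgroup of the Johnson kernel, arXiv:2603.29397.

\bibitem[FLP]{FLP} A. Fathi, F. Laudenbach and V. Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

\bibitem[Fr]{Fr83} D. Fried, Transitive Anosov flows and pseudo-Anosov maps, \emph{Topology} 22 (1983).

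\bibitem[FKN]{FKN} E. Friedgut, G. Kalai and A. Naor, Boolean functions whose Fourier transform is concentrated on the first two levels, \emph{Adv. in Appl. Math.} 29 (2002).

\bibitem[FWW]{FWW} M. Freedman, K. Walker and Z. Wang, Quantum $SU(2)$ faithfully detects mapping class groups modulo center, \emph{Geom. Topol.} 6 (2002).

\bibitem[Fu]{Fu} L. Funar, Torus bundles not distinguished by TQFT invariants, \emph{Geom. Topol.} 17 (2013).

\bibitem[GK]{GK} M. Gerber and A. Katok, Smooth models of Thurston's pseudo-Anosov maps, \emph{Ann. Sci. \'Ecole Norm. Sup.} 15 (1982).

\bibitem[Hu]{Hu} S.~Y. Husseini, Generalized Lefschetz numbers, \emph{Trans. Amer. Math. Soc.} 272 (1982).

\bibitem[JZ]{JZ} B. Jiang and H. Zheng, A trace formula for the forcing relation of braids, \emph{Topology} 47 (2008).

\bibitem[Kr]{Kr} D. Krammer, Braid groups are linear, \emph{Ann. of Math.} 155 (2002).

\bibitem[La]{La} R. Lawrence, Homological representations of the Hecke algebra, \emph{Comm. Math. Phys.} 135 (1990).

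\bibitem[Li]{Li} Y. Liu, Mapping classes are almost determined by their finite quotient actions, \emph{Duke Math. J.} 172 (2023).

\bibitem[Lo]{Lo} L. Lov\'asz, The rank of connection matrices and the dimension of graph algebras, \emph{European J. Combin.} 27 (2006).

\bibitem[Mo]{Mo} T. Moriyama, The mapping class group action on the homology of the configuration spaces of surfaces, \emph{J. London Math. Soc.} 76 (2007).

\bibitem[MT]{MT} H.~R. Morton and P. Traczyk, The Jones polynomial of satellite links around mutants, in \emph{Braids}, Contemp. Math. 78 (1988).

\bibitem[Ps]{Ps} L. Paris, Residual $p$ properties of mapping class groups and surface groups, \emph{Trans. Amer. Math. Soc.} 361 (2009).

\bibitem[Pa]{Pa} S. Park, Flow loops and quantum groups, arXiv:2605.21382.

\bibitem[Si]{Si} D. Sinha, Manifold-theoretic compactifications of configuration spaces, \emph{Selecta Math.} 10 (2004).

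\end{thebibliography}

\end{document}
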